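\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\zero}{\mathbf 0}
\newcommand{\bF}{\overline F}

\title[Bi-infinite geodesics with arbitrary upper tails]{Bi-infinite geodesics in last-passage percolation\\ with arbitrary upper tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all bi-infinite geodesics of planar directed last-passage percolation for i.i.d.\ weights with an integrable negative part. Almost surely, every weight on a non-trivial bi-infinite geodesic equals the essential supremum of the weights. Such geodesics therefore exist if and only if the maximal weights percolate. Atoms are allowed and nothing is assumed about the upper tail. In particular, the result covers every non-negative weight distribution, including those for which passage times grow superlinearly. The proof uses neither exact solvability nor regularity of the limit shape.
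\end{abstract}

\maketitle

\section{Introduction}

Directed last-passage percolation (LPP) places independent weights on the vertices of $\Z^2$ and asks for the heaviest up-right path between two points. It is a standard growth model of the Kardar--Parisi--Zhang class. Its maximizing paths play the role that geodesics play in first-passage percolation (FPP); see \cite{ADH} for background.

We study paths that are infinite in both directions and maximizing between any two of their vertices. Kesten \cite{Kes} records a question of Furstenberg about the existence of such paths in FPP. In planar LPP they are expected to be absent, with two evident exceptions: horizontal and vertical lines, and paths on which every weight takes the largest possible value. Coalescence and Busemann functions rule out a prescribed direction under suitable hypotheses \cite{LN,DH,GRS}. The difficulty is that the direction of a bi-infinite geodesic may depend on the weights.

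This difficulty was first overcome in solvable models. Basu, Hoffman, and Sly \cite{BHS} and Bal\'azs, Busani, and Sepp\"al\"ainen \cite{BBS} treated exponential weights. Groathouse, Janjigian, and Rassoul-Agha \cite{GJR} treated geometric weights. They also reduced the problem for weights with more than two moments to two hypotheses on the stationary model, which they verified using solvability. Alexander \cite{Ale} obtained a result for FPP under assumptions on curvature and fluctuations.

A recent manuscript of OpenAI \cite{OAI} excludes bi-infinite geodesics in planar FPP when the weights have no atoms and the minimum of four weights has a finite second moment. It relies on the theory of Ahlberg and Hoffman \cite{AH}. For LPP, Janjigian, Rassoul-Agha, and Sepp\"al\"ainen proved that the shape function is differentiable \cite{JRS1} and that every non-trivial semi-infinite geodesic is a Busemann geodesic \cite{JRS2}. Both results require more than four moments of the positive part of the weights, and more than one and two moments, respectively, of the negative part. A companion paper on bi-infinite geodesics is announced in \cite{JRS1} as being in preparation.

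Our main result, Theorem \ref{thm:main}, shows that the two evident exceptions are the only ones whenever the negative part of the weights is integrable. It removes both hypotheses of \cite{GJR} and every condition on the upper tail. It includes the heavy-tailed models of Hambly and Martin \cite{HM}, which have no finite shape function. It also applies when the maximal weights are critical or supercritical for oriented percolation.

The proof is built on the mixed second differences of the passage time in its two endpoints. These are non-negative, and they are a lattice version of the measures attached to difference profiles of the Airy sheet \cite{BGH}. We show that a geodesic which beats its competitors by a margin $\Delta$ accounts for at least $\Delta$ of their total. The idea of charging such a margin to a finite budget appears in \cite{OAI}, where the budget comes from Busemann functions. Our use of finite modifications goes back to \cite{BK,LN}, and the resampling in Section \ref{sec:heavy} is in the spirit of \cite{vdBK}.

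\section{Setting and the main result}

Let $\Omega=\R^{\Z^2}$, and let the weights $\w=(\w_x)_{x\in\Z^2}$ be i.i.d.\ under $\P$ with law $\mu$. The shifts act by $(T_z\w)_x=\w_{x+z}$. Throughout we assume that
\begin{equation}\label{standing}
\mu\text{ is not a point mass}\quad\text{and}\quad \E[\w_\zero^-]<\infty .
\end{equation}
A \emph{path} is a sequence of vertices with steps in $\{e_1,e_2\}$. A finite path $\pi$ has weight $W(\pi)=\sum_{x\in\pi}\w_x$. For $u\le v$ coordinatewise, $G_{u,v}$ is the largest weight of a path from $u$ to $v$, and a path attaining it is a \emph{geodesic}.

\begin{definition}
A bi-infinite path is a \emph{bi-infinite geodesic} if all its finite segments are geodesics. It is \emph{trivial} if it is a horizontal or a vertical line.
\end{definition}

Let $\w^*\in(-\infty,\infty]$ be the supremum of the support of $\mu$. Call a vertex $x$ \emph{maximal} if $\w_x=\w^*$, and a path \emph{maximal} if all its vertices are. Every maximal path is a geodesic.

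\begin{theorem}\label{thm:main}
Assume \eqref{standing}. With probability one, every non-trivial bi-infinite geodesic is maximal.
\end{theorem}

Let $\vec p_c$ be the critical probability of oriented site percolation on $\Z^2$.

\begin{cor}
Assume \eqref{standing}. If $\mu(\{\w^*\})\le\vec p_c$, in particular if the weights are unbounded above or have no atoms, then almost surely there is no non-trivial bi-infinite geodesic. If $\mu(\{\w^*\})>\vec p_c$, then almost surely non-trivial bi-infinite geodesics exist, and they are exactly the bi-infinite maximal paths.
\end{cor}

\begin{proof}
In the first case there is almost surely no infinite maximal path; at criticality this is the theorem of Bezuidenhout and Grimmett \cite{BG}, see also \cite{GH}. In the second case, with positive probability infinite maximal paths leave the origin both forward and backward. By ergodicity a bi-infinite maximal path exists almost surely. No line is maximal, because $\mu(\{\w^*\})<1$.
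\end{proof}

Two comments on the scope of the theorem are in order.

a) The condition $\E[\w_\zero^-]<\infty$ is used in Lemma \ref{lem:light} and, more essentially, to control nearly horizontal and nearly vertical geodesics through Lemma \ref{lem:psi}. We expect the theorem to hold without it, but we do not prove this.

b) The theorem is qualitative. It does not give a polynomial rate such as the one obtained in \cite{GJR} for geometric weights.

\medskip
{\bf Organization of the paper:} Section \ref{sec:gaps} defines the gap of a geodesic and bounds it by mixed increments. Section \ref{sec:measure} turns these increments into an invariant measure on bi-infinite geodesics, under Assumption \ref{ass}. Section \ref{sec:light} proves the theorem under that assumption. Section \ref{sec:heavy} treats heavy upper tails and completes the proof. Appendix \ref{app} verifies Assumption \ref{ass} for the remaining distributions.

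\subsection{Notation}
We write $\N=\{1,2,\dots\}$, $d=e_1-e_2$, and $\bF(s)=\P(\w_\zero\ge s)$. The \emph{level} of $x$ is $x_1+x_2$. Paths are indexed by level: $\gamma_t$ is the vertex of $\gamma$ on level $t$, and $\gamma(t)$ is its first coordinate. The symbols $\gamma_{s:t}$ and $\gamma_I$ denote segments.

We write $\gamma\preceq\lambda$ if $\gamma(t)\le\lambda(t)$ on all common levels, and say that $\lambda$ is to the \emph{right} of $\gamma$. The same order is used for vertices on one level. The paths $\gamma\vee\lambda$ and $\gamma\wedge\lambda$ are the levelwise maximum and minimum. Two paths cannot change their order without meeting.

A \emph{corner} is a vertex at which a path changes direction. At an \emph{upper corner} it arrives by $e_2$ and leaves by $e_1$. A path with displacement $(k,l)$ has at most $2(k\wedge l)$ corners.

Events that assert the existence of a path with Borel properties are analytic, and we work with the completion of $\P$. Constants $C$ may depend on $\mu$ and change from line to line.

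\section{Gaps and mixed increments}\label{sec:gaps}

If two paths $\sigma,\tau$ span the same levels, then
\begin{equation}\label{lattice}
W(\sigma\vee\tau)+W(\sigma\wedge\tau)=W(\sigma)+W(\tau).
\end{equation}
Hence if $\sigma$ and $\tau$ are geodesics and the endpoints of $\sigma$ are weakly left of those of $\tau$, then $\sigma\wedge\tau$ and $\sigma\vee\tau$ are geodesics too. It follows that there is a rightmost geodesic $\rho_{u,v}$ from $u$ to $v$, and that it moves to the right with $u$ and $v$. Segments of rightmost geodesics are rightmost. So two rightmost geodesics that share two vertices agree between them. A bi-infinite geodesic is \emph{rightmost} if all its finite segments are.

\begin{lemma}\label{lem:steps}
Almost surely, every non-trivial bi-infinite geodesic takes steps of both kinds infinitely often, both forward and backward.
\end{lemma}

\begin{proof}
Suppose its last vertical step goes from $z$ to $z+e_2$. Postponing this step by $k$ units changes the weight by $\sum_{i=1}^k(\w_{z+ie_1}-\w_{z+e_2+(i-1)e_1})$. This is a non-degenerate symmetric random walk, so almost surely it is positive for some $k$. The other three cases follow by symmetry.
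\end{proof}

For a bi-infinite path $\gamma$ and a finite interval $I$ of levels, define
\[
\Delta^+_I(\gamma)=\inf\bigl\{W(\gamma_{s:t})-W(\sigma)\bigr\}.
\]
The infimum is over $s<\min I$, $t>\max I$, and paths $\sigma$ from $\gamma_s$ to $\gamma_t$ that are strictly right of $\gamma$ on every level in $I$. Define $\Delta_I^-(\gamma)$ in the same way with paths strictly to the left. Both quantities are non-decreasing in $I$. The \emph{gap} of $\gamma$ is
\[
\Delta(\gamma)=\sup_I\Delta_I^+(\gamma).
\]

\begin{definition}
A non-trivial rightmost bi-infinite geodesic $\gamma$ is \emph{pinned at} $\gamma_t$ if $\Delta^+_{\{t\}}(\gamma)>0$ and $\Delta^-_{\{t\}}(\gamma)>0$. It is \emph{pinned} if it is pinned at some vertex.
\end{definition}

A pinned geodesic stays pinned if we raise finitely many weights on it or lower finitely many weights off it.

\begin{lemma}\label{lem:pin}
Suppose that almost surely there is no pinned geodesic. Then almost surely every non-trivial bi-infinite geodesic is maximal. If $\w^*=\infty$, it suffices to suppose that almost surely no geodesic is pinned at one of its upper corners.
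\end{lemma}

\begin{proof}
Let $\w$ satisfy the conclusion of Lemma \ref{lem:steps}. Let $\gamma$ be a non-trivial bi-infinite geodesic and $z\in\gamma$. Raise $\w_z$ by any $\e>0$. For large $n$, every path from $\gamma_{-n}$ to $\gamma_n$ that avoids $z$ is now lighter than the optimum by at least $\e$.

Let $\tilde\gamma$ be a subsequential limit of the new rightmost geodesics from $\gamma_{-n}$ to $\gamma_n$. It is a rightmost bi-infinite geodesic through $z$, and every detour that avoids $z$ loses at least $\e$. Since $\tilde\gamma\succeq\gamma$, it takes an $e_2$ step before $z$ and an $e_1$ step after $z$. Thus $\tilde\gamma$ is pinned at $z$. If $z$ is an upper corner of $\gamma$, then it is an upper corner of $\tilde\gamma$.

If $\w_z<\w^*$, then $\mu((\w_z,\infty))>0$. On the other hand, by Fubini's theorem, for almost every $\w$ and every $z$, replacing $\w_z$ by $\mu$-almost any value gives an environment outside a prescribed null set. Both claims follow; for the second, take $z$ to be an upper corner of $\gamma$.
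\end{proof}

For $v-u\in\N^2$ define the \emph{mixed increment}
\[
M(u,v)=G_{u,v}+G_{u+d,v+d}-G_{u+d,v}-G_{u,v+d}.
\]
Applying \eqref{lattice} to geodesics from $u+d$ to $v$ and from $u$ to $v+d$ shows that $M(u,v)\ge0$ in every environment. The next lemma is deterministic and is the basis of the paper.

\begin{lemma}\label{lem:mass}
Let $\gamma$ be the rightmost geodesic from $u_0$ to $v_0$, and let $I$ be an interval of levels. Suppose $\gamma$ takes an $e_2$ step before reaching $I$ and an $e_1$ step after leaving $I$. Let $\Delta>0$, and suppose every path from $u_0$ to $v_0$ that is strictly right of $\gamma$ on $I$ has weight at most $G_{u_0,v_0}-\Delta$. Then
\[
\sum M(u,v)\ge\Delta,
\]
where the sum is over $u\succeq u_0$ and $v\succeq v_0$, on the levels of $u_0$ and $v_0$, such that $v-u\in\N^2$, $\rho_{u,v}\succeq\gamma$, and $\rho_{u,v}$ meets $\gamma_I$.

The same holds after exchanging $e_1$ with $e_2$, ``strictly right'' with ``strictly left'', and $\succeq$ with $\preceq$, provided $M(u,v)$ is replaced by $M(u-d,v-d)$.
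\end{lemma}

\begin{proof}
Let $A$ be the set of vertices with level in $I$ that are weakly left of $\gamma$. Lower every weight in $A$ by $\Delta$, and let $\widetilde G$ and $\widetilde M$ refer to the new environment. For $i,j\ge0$ put $u_i=u_0+id$ and $v_j=v_0+jd$. Let $\phi(i,j)=G_{u_i,v_j}-\widetilde G_{u_i,v_j}$ if $u_i\le v_j$, and $\phi(i,j)=0$ otherwise. Then $\phi\ge0$ and $\phi(0,0)\ge\Delta$. The set $D=\{\phi>0\}$ consists of the $(i,j)$ for which $u_i\le v_j$ and every geodesic from $u_i$ to $v_j$ visits $A$.

Let $(i,j)\in D$. Since $\rho_{u_i,v_j}\succeq\gamma$ visits $A$, it passes through some $y\in\gamma_I$. Thus $u_i\le y\le v_j$, which shows that $D$ is finite. The assumption on the steps of $\gamma$ gives $v_j-u_i\in\N^2$. If $0\le i'\le i$ and $0\le j'\le j$, then $u_{i'}\le y\le v_{j'}$. Every geodesic from $u_{i'}$ to $v_{j'}$ is then weakly left of $\rho_{u_i,v_j}$, so it visits $A$. Hence $(i',j')\in D$.

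Consequently the mixed difference $\phi(i,j)+\phi(i+1,j+1)-\phi(i+1,j)-\phi(i,j+1)$ vanishes off $D$. On $D$ it equals $M(u_i,v_j)-\widetilde M(u_i,v_j)\le M(u_i,v_j)$. Its sum over all $i,j\ge0$ telescopes to $\phi(0,0)$. This proves the first claim.

The mirror image of this argument, run with leftmost geodesics, produces pairs $u\preceq u_0$, $v\preceq v_0$ for which no geodesic is strictly left of $\gamma$ on $I$. For these pairs $\rho_{u,v}\preceq\gamma$, because $\gamma$ is rightmost. Hence $\rho_{u,v}$ meets $\gamma_I$.
\end{proof}

For the rest of this section assume $\E|\w_\zero|<\infty$. For $0\le k\le n$ set
\[
\psi_n(k)=\E\,G_{\zero,(k,n-k)}-(n+1)\E\w_\zero .
\]
Then $\psi_n(0)=0$ and $\psi_n(k)=\psi_n(n-k)$. For $0<k<n$,
\[
m_n(k):=\E\,M\bigl(\zero,(k,n-k)\bigr)=2\psi_n(k)-\psi_n(k-1)-\psi_n(k+1).
\]
So $\psi_n$ is concave. Summing by parts twice gives
\begin{equation}\label{budget}
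\sum_{k=1}^{n-1}\min(k,n-k,J)\,m_n(k)=2\psi_n(J)\qquad\text{for integers }1\le J\le n/2 .
\end{equation}

An \emph{$n$-chord} is a pair $(u,v)$ with $v-u=(k,n-k)$ for some $0<k<n$. Suppose a set $A_{u,v}$ of at most $c_k$ vertices is assigned to each $n$-chord in a shift-covariant way. Shift invariance then gives
\begin{equation}\label{transport}
\E\sum_{(u,v)}M(u,v)\mathbf 1\{\zero\in A_{u,v}\}\le\sum_{k=1}^{n-1}c_k\,m_n(k).
\end{equation}
The same bound holds with $M(u-d,v-d)$ in place of $M(u,v)$.

\section{An invariant measure on bi-infinite geodesics}\label{sec:measure}

In this section and the next we work under the following assumption.

\begin{assumption}\label{ass}
$\E|\w_\zero|<\infty$ and $\displaystyle\lim_{\delta\searrow0}\ \limsup_{n\to\infty}\ n^{-1}\psi_n(\lceil\delta n\rceil)=0$.
\end{assumption}

By Lemma \ref{lem:psi}, it holds if $\sup_{s>0}s^{2.1}\bF(s)<\infty$. By concavity it implies $\psi_n(k)\le Cn$ for all $n\ge1$ and all $k$.

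We use the following theorem of Koml\'os \cite{Kom}. Every $L^1$-bounded sequence of random variables has a subsequence such that the Ces\`aro means of each further subsequence converge almost surely to one and the same integrable limit.

\begin{propo}\label{prop:nu}
There are measures $\nu^3\le\nu^4\le\cdots$ on bi-infinite paths, depending measurably on $\w$, such that the following hold with $\nu=\lim_j\nu^j$.
\begin{enumerate}
\item[(a)] Each $\nu^j$ is shift-covariant and is carried by rightmost bi-infinite geodesics. Moreover $\E\,\nu^j\{\lambda:\zero\in\lambda\}<\infty$.
\item[(b)] $\E\,\nu\{\lambda:\lambda\text{ has a corner at }\zero\}<\infty$.
\item[(c)] Almost surely, for every non-trivial rightmost bi-infinite geodesic $\gamma$ and every finite interval $I$,
\[
\nu\{\lambda\succeq\gamma:\lambda\text{ meets }\gamma_I\}\ge\Delta_I^+(\gamma)
\quad\text{and}\quad
\nu\{\lambda\preceq\gamma:\lambda\text{ meets }\gamma_I\}\ge\Delta_I^-(\gamma).
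\]
\end{enumerate}
\end{propo}

\begin{proof}
Let $n\ge4$, $j\ge3$, and $J=\lceil n/j\rceil$. Give each $n$-chord $(u,v)$ the mass
\[
n^{-1}\bigl(M(u,v)+M(u-d,v-d)\bigr).
\]
Call the chord \emph{central} if both coordinates of $v-u$ are at least $J$. For a finite path $\pi$, let $X_n^j(\pi)$ be the total mass of the central chords for which $\rho_{u,v}$ contains $\pi$. Let $R_n^j(z)$ be the total mass of the other chords for which $\rho_{u,v}$ has a corner at $z$. By \eqref{budget} and \eqref{transport},
\begin{equation}\label{L1}
\E X_n^j(\pi)\le 8j\,\psi_n(J)/n\le Cj
\quad\text{and}\quad
\E R_n^j(z)\le8\psi_n(J)/n .
\end{equation}
Likewise, the expected mass of all chords with a corner at $z$ is at most $8\psi_n(\lfloor n/2\rfloor)/n\le C$.

By the theorem of Koml\'os and a diagonal argument, there is one subsequence of $n$ along which the Ces\`aro means of all these countably many variables converge almost surely. Call the limits $X^j(\pi)$ and $R^j(z)$. They are shift-covariant, $X^j$ is non-decreasing in $j$, and $R^j$ is non-increasing in $j$. By Fatou's lemma and Assumption \ref{ass}, $R^j(z)\to0$ almost surely as $j\to\infty$.

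The expected mass of the central chords that end at a given vertex is at most $Cj/n$, and the same is true for starting points. Hence $X^j(\pi)$ equals the sum of $X^j$ over the two forward extensions of $\pi$ by one step, and also the sum over the two backward extensions. Kolmogorov's extension theorem gives a measure $\nu^j$ with $\nu^j\{\lambda:\lambda\supset\pi\}=X^j(\pi)$. Note that $X^j(\pi)=0$ unless $\pi$ is a rightmost geodesic. Parts (a) and (b) now follow from Fatou's lemma and monotone convergence.

We prove the first bound in (c); the second is its mirror image. By Lemma \ref{lem:steps}, there is $L_0$ such that $I\subset[-L_0,L_0]$ and, within these levels, $\gamma$ takes steps of both kinds before $I$ and after $I$. Let $Z$ be the finite set of vertices within $\ell^1$-distance $2L_0$ of $\gamma_I$. A path that is weakly right of $\gamma$ on $[-L_0,L_0]$ and meets $\gamma_I$ takes steps of both kinds on these levels. So it has a corner in $Z$.

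For $L\ge L_0$, let $\mathcal C_L$ be the finite set of paths on the levels $[-L,L]$ that are weakly right of $\gamma$ and meet $\gamma_I$. For $n>2L$, apply Lemma \ref{lem:mass} to each of the $n-2L+1$ segments $\gamma_{s:s+n}$ that cover these levels. This gives
\[
\sum_{\pi\in\mathcal C_L}X_n^j(\pi)+\sum_{z\in Z}R_n^j(z)\ge\Bigl(1-\frac{2L}n\Bigr)\Delta_I^+(\gamma).
\]
Pass to the Ces\`aro limit, then let $L\to\infty$, and finally let $j\to\infty$.
\end{proof}

Define the finite measure $Q^j(d\w,d\lambda)=\mathbf 1\{\lambda_0=\zero\}\,\nu^j_\w(d\lambda)\,\P(d\w)$. Let $\Theta$ be the invertible map that moves the origin one step along the path:
\[
\Theta(\w,\lambda)=\bigl(T_{\lambda_1}\w,\ (\lambda_{t+1}-\lambda_1)_{t\in\Z}\bigr).
\]
For $i=1,2$, covariance shows that $\Theta$ carries the restriction of $Q^j$ to $\{\lambda_1=e_i\}$ onto its restriction to $\{\lambda_{-1}=-e_i\}$. So $Q^j$ is $\Theta$-invariant. By the ergodic theorem, almost surely $\nu$-almost every path has a \emph{velocity}
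\[
V(\lambda)=\lim_{t\to\infty}\lambda(t)/t=\lim_{t\to-\infty}\lambda(t)/t .
\]

\begin{lemma}\label{lem:fork}
Almost surely, for $\nu\otimes\nu$-almost every $(\lambda,\lambda')$, if $V(\lambda)=V(\lambda')$ then $\lambda$ and $\lambda'$ are equal or disjoint.
\end{lemma}

\begin{proof}
It suffices to treat $\nu^j$ for a fixed $j$. Two distinct rightmost bi-infinite geodesics that meet have a first or a last common vertex. Let $F(z)$ be the $\nu^j\otimes\nu^j$-measure of the pairs with equal velocities for which $z$ is such a vertex. We must show that $F(\zero)=0$ almost surely.

Let $m(z)=\nu^j\{\lambda:z\in\lambda\}$. Fix $K,\eta>0$ and $n\in\N$. Call $\lambda$ \emph{tame} if
\[
m(\lambda_0)\le K\quad\text{and}\quad|\lambda(t)-\lambda(0)-V(\lambda)t|\le\eta n\quad\text{for }0\le t\le n .
\]
Let $F'(z)$ be the part of $F(z)$ that comes from pairs of tame paths. Let $b(z)$ be the $\nu^j$-measure of the paths through $z$ that are not tame. Then $F(z)\le F'(z)+2m(z)b(z)$.

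Tameness is preserved by the shift by $d$. Invariance under this shift shows that $\E b(z)$ equals $\beta:=Q^j\{\lambda\text{ is not tame}\}$ for every $z$. It also lets us compute $\sum_{t=0}^n\E F'(te_2)$ by fixing $\lambda_0=\zero$ and summing over all positions of the common vertex on the levels $0,\dots,n$. Each pair is counted at most twice. Two tame paths with equal velocities that meet on these levels satisfy $|\lambda(0)-\lambda'(0)|\le2\eta n$. Therefore
\[
\sum_{t=0}^n\E F'(te_2)\le2K^2(4\eta n+1).
\]
Since $(F,m)$ is stationary, for every $L>0$ we obtain
\[
\E\bigl[F(\zero);\,m(\zero)\le L\bigr]\le\frac{2K^2(4\eta n+1)}{n+1}+2L\beta .
\]
As $n\to\infty$ we have $\limsup\beta\le\E[m(\zero);\,m(\zero)>K]$. Now let $\eta\to0$ and then $K\to\infty$.
\end{proof}

\begin{propo}\label{prop:atoms}
There is an event $\Omega_0$ of probability one with the following properties.
\begin{enumerate}
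\item[(a)] For $\w\in\Omega_0$, every pinned geodesic has a velocity and a finite gap.
\item[(b)] For $\w\in\Omega_0$, distinct pinned geodesics with the same velocity are disjoint.
\item[(c)] Suppose $\w,\w'\in\Omega_0$ differ at finitely many vertices and $\gamma$ is pinned in both. Then $\gamma$ has the same gap in both.
\end{enumerate}
\end{propo}

\begin{proof}
Let $\gamma$ be pinned at $y$. By Proposition \ref{prop:nu}(c), $\nu$ gives positive mass to the paths $\lambda^+\succeq\gamma$ through $y$, and to the paths $\lambda^-\preceq\gamma$ through $y$. Ordered paths that have velocities have the same velocity, as one sees by letting $t\to\infty$ and $t\to-\infty$. By Lemma \ref{lem:fork}, almost every such pair satisfies $\lambda^-=\lambda^+$, and so both paths equal $\gamma$. Thus \emph{every pinned geodesic is an atom of $\nu$}. In particular it has a velocity, and (b) follows from Lemma \ref{lem:fork}.

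For the same reason, $\nu$-almost every $\lambda\succeq\gamma$ that meets $\gamma$ equals $\gamma$. Proposition \ref{prop:nu}(c) then gives $\Delta(\gamma)\le\nu(\{\gamma\})$. This is finite by Proposition \ref{prop:nu}(b), because $\gamma$ has a corner. This proves (a).

For (c), let $Q=\sum_jc_jQ^j$, with $c_j>0$ chosen so that $Q$ is finite. The function $f(\w,\lambda)=\arctan\Delta(\lambda)$, with the gap computed in $\w$, is bounded, measurable, and $\Theta$-invariant. Choose bounded functions $f_i$, each depending on finitely many weights and finitely many steps of $\lambda$, with $\sum_i\|f_i-f\|_{L^1(Q)}<\infty$. Set
\[
\Phi=\limsup_{i\to\infty}\ \limsup_{n\to\infty}\ \frac1n\sum_{t=0}^{n-1}f_i\circ\Theta^t .
\]
By the ergodic theorem, the inner limit is the conditional expectation of $f_i$ given the invariant $\sigma$-algebra. Hence $\Phi=f$ holds $Q$-almost everywhere. By covariance, almost surely $\arctan\Delta(\gamma)=\Phi(T_{\gamma_0}\w,\gamma-\gamma_0)$ for every atom $\gamma$ of $\nu$. Changing finitely many weights affects only finitely many of the terms $f_i\circ\Theta^t$ for each $i$, so it does not change $\Phi$.
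\end{proof}

\section{Non-existence for light upper tails}\label{sec:light}

We now show that a finite modification can always change the gap of a pinned geodesic.

\begin{theorem}\label{thm:light}
Under \eqref{standing} and Assumption \ref{ass}, almost surely there is no pinned geodesic.
\end{theorem}

\begin{proof}
We shrink $\Omega_0$ by a null set in two ways. First, we require all weights to lie in the support of $\mu$. Second, we apply the Poincar\'e recurrence theorem to $T_d$ to obtain the following property for every interval $U$ with rational endpoints. If some pinned geodesic has its velocity in $U$, then pinned geodesics with velocities in $U$ cross level $0$ arbitrarily far to the right.

Let $\Omega_1$ be the set of $\w\in\Omega_0$ such that, for each finite $F\subset\Z^2$, replacing the weights in $F$ by $\mu^{\otimes F}$-almost any values gives an element of $\Omega_0$. By Fubini's theorem $\P(\Omega_1)=1$. Fix $\w\in\Omega_1$ and suppose that it has a pinned geodesic.

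\smallskip
\emph{Step 1. Every pinned geodesic is maximal.} Let $\gamma$ be pinned and let $z\in\gamma$ have $\w_z<\w^*$. We can raise $\w_z$ by some $\kappa>0$ while staying in $\Omega_0$. Then $\gamma$ is still pinned, and $\Delta_I^+(\gamma)$ grows by $\kappa$ for every $I$ that contains the level of $z$. So the finite number $\Delta(\gamma)$ grows by $\kappa$. This contradicts Proposition \ref{prop:atoms}(c).

\smallskip
\emph{Step 2. There is $\e>0$ such that every non-maximal weight is at most $\w^*-\e$.} Let $\gamma$ be pinned at $z=\gamma_t$, and let $0<\e\le\Delta^+_{\{t\}}(\gamma)\wedge\Delta^-_{\{t\}}(\gamma)$ be finite. Suppose $\mu((\w^*-\e,\w^*))>0$. Then we can lower $\w_z=\w^*$ by some $\kappa\in(0,\e)$ while staying in $\Omega_0$. The path $\gamma$ remains a rightmost geodesic pinned at $z$, and its gap drops by $\kappa$. This is again a contradiction.

\smallskip
\emph{Step 3. Pinned geodesics have at most two different velocities.} Suppose there are three, and let $\gamma$ be a pinned geodesic with the middle one. Let $\alpha$ be a pinned geodesic with a larger velocity, and let $s$ be the last level on which $\alpha$ meets $\gamma$. By recurrence there is a pinned geodesic $\beta$ with $V(\beta)<V(\gamma)$ that is strictly right of $\gamma$ on levels $s$ and $s+1$. Let $t>s+1$ be the first later level on which $\beta$ meets $\gamma$. Then $(\alpha\wedge\beta)_{s:t}$ is a maximal path from $\gamma_s$ to $\gamma_t$, and it is strictly right of $\gamma$ in between. This is impossible, because $\gamma$ is rightmost.

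\smallskip
\emph{Step 4. Conclusion.} Fix a pinned geodesic $\gamma$ and an integer $k$ with $k\e>\Delta(\gamma)$. By Step 3 and recurrence, infinitely many pinned geodesics with velocity $V(\gamma)$ cross level $0$ to the right of $\gamma$. By Proposition \ref{prop:atoms}(b), we can choose pairwise disjoint pinned geodesics $\gamma=\gamma^0\preceq\gamma^1\preceq\dots\preceq\gamma^k$.

Let $\sigma$ be a path from $\gamma_s$ to $\gamma_t$ that meets $\gamma^k$. For $0\le i<k$, the path $(\sigma\vee\gamma^i)\wedge\gamma^{i+1}$ joins $\gamma^i_s$ to $\gamma^i_t$. It is weakly right of $\gamma^i$ and differs from it. Since $\gamma^i$ is rightmost, this path has a non-maximal vertex. That vertex belongs to $\sigma$ and lies strictly between $\gamma^i$ and $\gamma^{i+1}$. Hence $\sigma$ has at least $k$ non-maximal vertices.

Now consider the vertices on the levels $I=[1,k]$ that lie strictly between $\gamma$ and $\gamma^k$. Replace each maximal weight among them by a non-maximal one. Since $\mu$ is not a point mass, we can do this while staying in $\Omega_0$. The path $\gamma$ remains pinned and maximal.

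Any detour that is strictly right of $\gamma$ on $I$ either meets $\gamma^k$ or passes through $k$ of these vertices. In both cases it now has at least $k$ non-maximal vertices. So the new gap is at least $k\e>\Delta(\gamma)$, which contradicts Proposition \ref{prop:atoms}(c).
\end{proof}

\section{Non-existence for heavy upper tails}\label{sec:heavy}

When the upper tail is heavy, geodesics are forced through a sparse set of vertices. There are too few geodesics between such vertices to supply corners at a positive density.

Throughout this section we fix $p\in\{1.9,\,2.1\}$ and suppose that
\begin{equation}\label{heavy}
\sup_{s>0}s^p\,\bF(s)=\infty .
\end{equation}
The function $s^p\bF(s)$ is upper semicontinuous. So there is a sequence of values $K\to\infty$ along which $K^p\bF(K)\to\infty$ and $s^p\bF(s)\le K^p\bF(K)$ for $0<s\le K$. All limits below are taken along this sequence. Set
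\[
N=\frac1{\bF(K)},\quad\Lambda=\log N,\quad s_0=KN^{-1/p},\quad
r=\Bigl\lfloor \frac{N^{1/p}}\Lambda\Bigr\rfloor,\quad
h=\Bigl\lceil\frac{2\Lambda^4N}r\Bigr\rceil .
\]
Then $N\to\infty$, $s_0\to\infty$, and
\begin{equation}\label{record}
\bF(s)\le(s_0/s)^p\quad\text{for }0<s\le K .
\end{equation}

Call a vertex \emph{heavy} if its weight is at least $K\Lambda^{-40}$. This has probability $\theta\le\Lambda^{84}/N$. A path is \emph{light} if it has no heavy vertex. A finite path \emph{spans} the lattice rectangle that has its endpoints as opposite corners. If this rectangle has $a$ columns and $b$ rows, the \emph{width} of the path is $a\wedge b$.

\begin{lemma}\label{lem:light}
With probability tending to one, every light geodesic $\sigma$ in $B=[-N^2,N^2]^2$ has the following properties.
\begin{enumerate}
\item[(a)] It has fewer than $\Lambda^2N$ vertices.
\item[(b)] For any disjoint segments of $\sigma$ with $r$ vertices each, the sum of their widths is at most $h$.
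\end{enumerate}
\end{lemma}

\begin{proof}
Define $\w'\le\w$ by replacing each heavy weight by an independent sample from $\mu$ conditioned on $(-\infty,K\Lambda^{-40})$. Then $\w'$ is i.i.d.\ and independent of the set $\{x:\w_x\ge K\}$.

For $u\le v$ in $B$, let $Y_{u,v}$ be the set of $y$ such that raising $\w'_y$ to $K$ strictly increases $G_{u,v}(\w')$. Given $\w'$, the probability that $Y_{u,v}$ contains no $y$ with $\w_y\ge K$ is at most $\exp(-|Y_{u,v}|/N)$. There are $O(N^8)$ pairs $(u,v)$. So with probability tending to one, each $Y_{u,v}$ with at least $\Lambda^2N$ elements contains such a $y$.

If $\sigma$ is a light geodesic from $u$ to $v$, then it is also an $\w'$-geodesic, and $G_{u,v}(\w)=G_{u,v}(\w')$. So $Y_{u,v}$ contains no $y$ with $\w_y\ge K$. On the event just described we therefore have
\begin{equation}\label{Ysmall}
|Y_{u,v}|<\Lambda^2N .
\end{equation}
Since $\sigma\subset Y_{u,v}$, this proves (a).

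Call a rectangle in $B$ with $a$ columns and $b$ rows \emph{admissible} if $\Lambda^2\le a,b\le r$ and $ab\le\Lambda^3N$. We claim that, with probability tending to one, every admissible rectangle $R$ has two properties:
\begin{enumerate}
\item[(i)] Every light path in $R$ satisfies $\sum_x\w_x^+\le K/3$.
\item[(ii)] In at least three quarters of the rows of $R$, and three quarters of its columns, the sum of $(\w'_x)^-$ is at most $K/6$.
\end{enumerate}

For (i), consider the $O(\Lambda)$ thresholds $s_i=2^is_0\le K\Lambda^{-40}$, $i\ge0$. Use Lemma \ref{lem:count}, \eqref{record}, and a union bound. With probability tending to one, for all such $i$ and $R$, a path in $R$ has at most
\[
C\bigl(2^{-ip/2}\sqrt{ab}+2^{-ip}r+\Lambda^2\bigr)
\]
vertices of weight at least $s_i$. Splitting the weights of a light path into dyadic ranges gives
\[
\sum_x\w_x^+\le C\Bigl(rs_0+K\Lambda^{-38}+s_0\sqrt{ab}\,\sum_i2^{i(1-p/2)}\Bigr).
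\]
Here $rs_0\le K/\Lambda$. If $p=2.1$, the last term is at most $Crs_0$. If $p=1.9$, it is at most
\[
Cs_0\,(\Lambda^3N)^{1/2}\bigl(N^{1/p}\Lambda^{-40}\bigr)^{1-p/2}=CK\Lambda^{-1/2}.
\]
This proves (i).

For (ii), Markov's inequality shows that a given row fails with probability at most $Cr\,\E[\w_\zero^-]/K=o(1)$. The rows are independent. So more than $b/4$ of them fail with probability at most $e^{-b}\le e^{-\Lambda^2}$. The same holds for columns, and a union bound proves (ii).

Suppose a segment of $\sigma$ spans an admissible rectangle $R$. By (ii), at least half of the vertices $y\in R$ lie in both a good row and a good column. If such a $y$ is not on $\sigma$, reroute the segment through $y$ along the row and the column of $y$. In $\w'$, the vertices dropped weigh at most $K/3$ by (i). The vertices added, other than $y$, weigh at least $-K/3$. So the rerouted path is heavier once $\w'_y$ is raised to $K$. Thus
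\begin{equation}\label{Ylarge}
|R\cap Y_{u,v}|\ge|R|/2 .
\end{equation}

Now consider a segment with $r$ vertices and width $w\ge\Lambda^2$. Its rectangle has sides at most $r$ and area at least $rw/2$. Suppose the area exceeds $\Lambda^3N$. Deleting end vertices one at a time produces a segment with area in $[\Lambda^3N/2,\Lambda^3N]$. Its sides are at least $\Lambda^3N/(2r)\ge\Lambda^2$, so its rectangle is admissible. Then \eqref{Ylarge} contradicts \eqref{Ysmall}. Hence the original rectangle is admissible.

Disjoint segments span disjoint rectangles. By \eqref{Ysmall} and \eqref{Ylarge}, the widths that are at least $\Lambda^2$ sum to at most $4\Lambda^2N/r$. By (a), the other widths sum to at most $\Lambda^4N/r$. This proves (b).
\end{proof}

For a finite set $S\subset\N^2$, let $A(S)$ be the event that $\zero$ is a corner of $\rho_{u,v}$ for some heavy vertices $u,v$ with $v-u\in S$. Shift invariance gives
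\begin{equation}\label{pairs}
\P(A(S))\le\sum_{w\in S}\E\bigl[\mathbf 1\{\zero,w\text{ heavy}\}\cdot\#\{\text{corners of }\rho_{\zero,w}\}\bigr]\le2\theta^2\sum_{w\in S}(w_1\wedge w_2).
\end{equation}

\begin{theorem}\label{thm:heavy}
Assume \eqref{standing} and $\sup_{s>0}s^{2.1}\bF(s)=\infty$. Then almost surely no geodesic is pinned at one of its upper corners.
\end{theorem}

\begin{proof}
Fix $\e>0$. Let $E$ be the event that some rightmost bi-infinite geodesic $\gamma$ has an upper corner at $\zero$ and satisfies $\Delta^+_{\{0\}}(\gamma)\ge\e$. It suffices to show that $\P(E)=0$. Let $H$ be the event that the conclusion of Lemma \ref{lem:light} holds and $\zero$ is not heavy. Then $\P(H)\to1$.

\smallskip
\emph{Case 1: $\sup_ss^{1.9}\bF(s)=\infty$.} Take $p=1.9$. Up to powers of $\Lambda$, we have $r\approx N^{10/19}$ and $h\approx N^{9/19}$. In particular $h<r/4$ for large $N$.

On $E\cap H$, let $u$ be the last heavy vertex of $\gamma$ before $\zero$, and let $v$ be the first one after $\zero$. They exist by Lemma \ref{lem:light}(a). The segment $\sigma$ strictly between them is light and has fewer than $\Lambda^2N$ vertices.

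Suppose $\sigma$ has at least $r$ vertices. By Lemma \ref{lem:light}(b), each of its segments with $r$ vertices has at most $h$ rows or at most $h$ columns. Sliding a segment by one step changes these numbers by at most one, and $h<r/4$. So the same alternative holds for all these segments. Cover $\sigma$ by disjoint segments with $r$ vertices, together with one more such segment at its end. Then Lemma \ref{lem:light}(b) shows that $\sigma$ has width at most $2h$.

Thus $E\cap H\subset A(S)$, where
\[
S=\{w\in\N^2:|w|_1\le r+1\}\cup\{w\in\N^2:|w|_1\le2\Lambda^2N,\ w_1\wedge w_2\le3h\}.
\]
By \eqref{pairs},
\[
\P(E\cap H)\le C\theta^2\bigl(r^3+\Lambda^2Nh^2\bigr)\le\Lambda^C\bigl(N^{-8/19}+N^{-1/19}\bigr)\to0 .
\]

\smallskip
\emph{Case 2: $\sup_ss^{1.9}\bF(s)<\infty$.} Now $\E|\w_\zero|<\infty$. Take $p=2.1$, so that $r\approx N^{10/21}$ and $h\approx N^{11/21}$ up to powers of $\Lambda$. Let $n=\lfloor N^{3/5}\rfloor$ and $S=\{w\in\N^2:|w|_1\le n\}$. By \eqref{pairs}, $\P(A(S))\le C\theta^2n^3\to0$.

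Work on the event $E'=(E\cap H)\setminus A(S)$. A segment with $r$ vertices and width $w$ contains at most $2w$ corners of any path through it, counting its two endpoints. So by Lemma \ref{lem:light}(b), a light segment of a geodesic in $B$ contains at most $2h+r\le3h$ corners.

Call a corner of a path \emph{outer} if it is among the first $3h$ or the last $3h$ corners. Let $(u,v)$ be an $n$-chord for which $\rho_{u,v}$ has a corner at $\zero$. Since $A(S)$ fails, $\rho_{u,v}$ is light before $\zero$ or light after $\zero$. So $\zero$ is an outer corner.

Apply Lemma \ref{lem:mass} with $I=\{0\}$ to each of the $n-1$ segments $\gamma_{s:s+n}$ with $-n<s<0$. A path that is weakly right of $\gamma$ and passes through the upper corner $\zero$ has a corner there too. Hence, on $E'$,
\[
\sum_{n\text{-chords }(u,v)}M(u,v)\,\mathbf 1\{\zero\text{ is an outer corner of }\rho_{u,v}\}\ge(n-1)\e .
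\]
A path with displacement $(k,n-k)$ has at most $2\min(k,n-k,3h)$ outer corners. Taking expectations and using \eqref{transport} and \eqref{budget}, we get
\[
(n-1)\,\e\,\P(E')\le4\psi_n(3h).
\]
Since $11/21<0.9\cdot3/5$, we have $h=o(n^{0.9})$. By Lemma \ref{lem:psi}(b), the right-hand side is $o(n)$. So $\P(E')\to0$, and hence $\P(E)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\sup_ss^{2.1}\bF(s)<\infty$, then Assumption \ref{ass} holds by Lemma \ref{lem:psi}(a). The claim follows from Theorem \ref{thm:light} and Lemma \ref{lem:pin}. Otherwise $\w^*=\infty$, and the claim follows from Theorem \ref{thm:heavy} and Lemma \ref{lem:pin}.
\end{proof}

\appendix
\section{Verifying Assumption \ref{ass}}\label{app}

The estimates in this appendix are elementary versions of those of Martin \cite{Mar}. For a rectangle $R$ with $a$ columns and $b$ rows, let $H_s(R)$ be the largest number of vertices of weight at least $s$ on a path in $R$.

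\begin{lemma}\label{lem:count}
Let $\tau=\bF(s)$. For every positive integer $k\ge100\bigl(\sqrt{\tau ab}+\tau(a+b)\bigr)$, we have $\P(H_s(R)\ge k)\le2^{-k}$. Moreover,
\[
\E H_s(R)\le C\bigl(\min(\sqrt{\tau ab},\tau ab)+\tau(a+b)\bigr).
\]
\end{lemma}

\begin{proof}
If $\tau>1/100$, then $k>a+b$ and the probability is zero. Otherwise, note that at most $\binom{a+k-1}k\binom{b+k-1}k$ sets of $k$ vertices lie on a path in $R$. Hence the probability is at most
\[
\Bigl(\frac{e^2\tau(a+k)(b+k)}{k^2}\Bigr)^k\le\bigl(e^2(10^{-4}+2\cdot10^{-2})\bigr)^k\le2^{-k}.
\]
This gives the bound on the mean when $\tau ab\ge1$. When $\tau ab<1$, use $\E H_s(R)\le\tau ab$.
\end{proof}

\begin{lemma}\label{lem:psi}
Assume \eqref{standing}. Let $n\to\infty$ and let $k=k(n)\ge1$. Then $\psi_n(k)=o(n)$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\sup_ss^{2.1}\bF(s)<\infty$ and $k=o(n)$;
\item[(b)] $\sup_ss^{1.9}\bF(s)<\infty$ and $k=o(n^{0.9})$.
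\end{enumerate}
In particular, the tail condition in {\rm(a)} implies Assumption \ref{ass}.
\end{lemma}

\begin{proof}
Fix $L\ge1$ and let $\w^L_x=(-L)\vee(\w_x\wedge L)$. Then $\w_x\le\w_x^L+(\w_x-L)^+$. Let $R$ be the rectangle with corners $\zero$ and $(k,n-k)$, so that $a=k+1$ and $b=n-k+1$.

By Hoeffding's lemma, the expected maximum of the $\w^L$-weights of the $\binom nk$ paths is at most
\[
(n+1)\E\w^L_\zero+L\sqrt{2(n+1)\log\tbinom nk}=(n+1)\E\w_\zero^L+o(n).
\]
Along any path in $R$, the sum of $(\w_x-L)^+$ is at most $\int_L^\infty H_s(R)\,ds$. Lemma \ref{lem:count} now gives
\[
\psi_n(k)\le o(n)+Cn\,\E\bigl[(|\w_\zero|-L)^+\bigr]+C\int_1^\infty\min\Bigl(\sqrt{\bF(s)ab},\ \bF(s)ab\Bigr)ds .
\]
In case (a) the integral is at most $C\sqrt{ab}=o(n)$. In case (b), splitting it at $s=(ab)^{1/1.9}$ bounds it by $C(ab)^{1/1.9}=o(n)$. Divide by $n$, let $n\to\infty$, and then let $L\to\infty$. Since $\psi_n\ge0$ and the sequence $k(n)$ is arbitrary, the last assertion follows from (a).
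\end{proof}

\end{document}
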